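\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\aw}{\operatorname{aw}}
\newcommand{\subw}{\operatorname{subw}}
\newcommand{\fhtw}{\operatorname{fhtw}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\homs}[2]{\#\mathsf{Hom}(#1\to #2)}
\newcommand{\subs}[2]{\#\mathsf{Sub}(#1\to #2)}
\newcommand{\indsubs}[2]{\#\mathsf{IndSub}(#1\to #2)}
\newcommand{\FPT}{\mathsf{FPT}}
\newcommand{\SW}{\#\mathsf{W[1]}}
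\newcommand{\CSP}{\#\textup{\textsc{CSP}}}
\newcommand{\Jn}{\#\textup{\textsc{Join}}}
\newcommand{\DMot}{\#\textup{\textsc{DirMotif}}_{\mathrm d}}
\newcommand{\DHom}{\#\textup{\textsc{DirHom}}_{\mathrm d}}
\newcommand{\DSub}{\#\textup{\textsc{DirSub}}_{\mathrm d}}
\newcommand{\DInd}{\#\textup{\textsc{DirIndSub}}_{\mathrm d}}

\title{A Complete Dichotomy for Pattern Counting in Directed Graphs,\\ Parameterised by the Outdegree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider counting small patterns in a directed graph $\vec G$ when the parameter includes the maximum outdegree of $\vec G$. Bressan, Lanzinger and Roth (STOC 2023) classified two such problems, counting copies and counting induced copies, under the Exponential Time Hypothesis. We classify \emph{all} finite linear combinations of homomorphism counts. A class of them is fixed-parameter tractable if the reachability hypergraphs of its terms have bounded adaptive width, and is $\SW$-hard otherwise. For width $w$ our algorithm has exponent $O(w\log w)$, and our reduction encodes $\Omega(w/\log w)$ arbitrary constraints. For copies and induced copies we show that $w$ is within a constant factor of the fractional cover number and of the source number, respectively, so the earlier classification is a special case.

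The main ingredient settles an open problem on constraints of unbounded arity: \emph{counting} the solutions of a constraint satisfaction problem is fixed-parameter tractable on every class of hypergraphs of bounded submodular width. Marx (JACM 2013) proved this for deciding whether a solution exists. We also obtain a complete dichotomy for counting homomorphisms into degenerate graphs, and show that submodular width exceeds adaptive width by at most a logarithmic factor.
\end{abstract}

\section{Introduction}
Given a small directed graph $\vec H$, the pattern, and a large directed graph $\vec G$, the host, we want to know how often $\vec H$ occurs in $\vec G$. There are many ways to make ``occurs'' precise: as a subgraph, as an induced subgraph, as a homomorphic image, or as a vertex set with some prescribed property. Curticapean, Dell and Marx~\cite{CDM17} showed that such counts have a common form. In the directed setting, a \emph{directed motif parameter} is a function
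\[
 \zeta(\vec G)=\sum_{\vec F}\iota(\vec F)\cdot\homs{\vec F}{\vec G},
\]
where $\vec F$ ranges over isomorphism types of nonempty digraphs and $\iota$ takes finitely many nonzero rational values. The digraphs with $\iota(\vec F)\ne0$ form the \emph{support} of $\zeta$. We encode $\zeta$ by listing them with their coefficients, and write $|\zeta|$ for the length of the list.

Hosts often have small maximum outdegree $d(\vec G)$, and then the image of a pattern vertex leaves few choices for everything reachable from it. This suggests the following problem, for a class $\cZ$ of directed motif parameters.

\medskip
\begin{tabular}{ll}
\multicolumn{2}{l}{$\DMot(\cZ)$}\\
Input: & $\zeta\in\cZ$ and a digraph $\vec G$\\
Output: & $\zeta(\vec G)$\\
Parameter: & $|\zeta|+d(\vec G)$
\end{tabular}
\medskip

\noindent The special cases that count homomorphisms, copies and induced copies of patterns from a class $\vec C$ are denoted by $\DHom(\vec C)$, $\DSub(\vec C)$ and $\DInd(\vec C)$.

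Bressan, Lanzinger and Roth~\cite{BLR23} classified the last two problems under the Exponential Time Hypothesis (ETH). They did not classify the general problem, or even $\DHom$. Their algorithm needs bounded fractional hypertree width, their hardness proof needs unbounded adaptive width, and there are classes with neither property. The same gap has been open for counting the solutions of constraint satisfaction problems; see~\cite{BBDRW25,KR26,Lan26} for recent statements. In this paper we close it.

Section~\ref{sec:results} states the results, and Section~\ref{sec:overview} explains the proofs and their relation to earlier work. The remaining sections contain the proofs.

\section{Results}\label{sec:results}
A \emph{source component} of a digraph $\vec F$ is a strongly connected component that no arc enters. For a vertex or vertex set $S$, let $R(S)$ be the set of vertices reachable from $S$, including $S$. The \emph{reachability hypergraph} $\cR(\vec F)$ has vertex set $V(\vec F)$ and one edge $R(S)$ for each source component $S$. We write $\aw$ for adaptive width, whose definition is recalled in Section~\ref{sec:prelims}.

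\begin{definition}
The \emph{width} $w(\zeta)$ of a directed motif parameter is the maximum of $\aw(\cR(\vec F))$ over all $\vec F$ in its support.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\cZ$ be a recursively enumerable class of directed motif parameters. If $\cZ$ has bounded width, then $\DMot(\cZ)$ is fixed-parameter tractable. Otherwise it is $\SW$-hard.
\end{theorem}

Both directions are quantitative. Refutations of ETH have recently been announced (see~\cite{MIT26}), so we state the lower bound as an unconditional reduction. An instance of $\Jn_t$ of \emph{arity} $L$ consists of at most $t$ constraints on Boolean variables, each given by a truth table on at most $L$ variables. Every variable occurs in some constraint, and the task is to count the satisfying assignments. Throughout, constants in $O$, $\Omega$ and $\Theta$ are absolute, and $f$ denotes a computable function that may change between occurrences.

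\begin{theorem}\label{thm:bounds}
There is a constant $c_0>0$ such that the following holds for every directed motif parameter $\zeta$, with $w=w(\zeta)$.
\begin{enumerate}
\item One can compute $\zeta(\vec G)$ in time $f(|\zeta|,d(\vec G))\cdot|\vec G|^{O(w\log 2w)}$.
\item If $t\le c_0w/\log 2w$, then $\Jn_t$ can be solved in time $f(|\zeta|)\cdot2^{O(L)}$ with an oracle for $\zeta$, queried only on hosts of outdegree at most $f(|\zeta|)$.
\end{enumerate}
\end{theorem}

Next we determine the width for the two problems of~\cite{BLR23}. The \emph{source number} $\alpha_s(\vec H)$ is the number of source components. The \emph{fractional cover number} $\rho^*(\vec H)$ is the least total weight, required to be at least $1$, of a nonnegative weighting of the source components in which every vertex outside them is reached by weight at least $1$.

\begin{theorem}\label{thm:widths}
For every digraph $\vec H$,
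\[
 w\big(\subs{\vec H}{\star}\big)=\Theta(\rho^*(\vec H))
 \qquad\text{and}\qquad
 w\big(\indsubs{\vec H}{\star}\big)=\Theta(\alpha_s(\vec H)).
\]
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:widths} give the classifications in Table~\ref{tab:main}. Its first two rows contain the main theorem of~\cite{BLR23}. The last two rows need our new algorithm. For example, Marx~\cite{Marx11} constructed hypergraphs of bounded adaptive width and unbounded fractional hypertree width. For each edge, add a new source with arcs to the vertices of that edge. The reachability hypergraphs of the resulting patterns still have both properties, so neither side of~\cite{BLR23} applies to counting their homomorphisms. By Theorem~\ref{thm:main} the problem is fixed-parameter tractable.

\begin{table}[t]\centering
\begin{tabular}{lll}
\toprule
Problem & FPT if bounded, else $\SW$-hard & Previously\\
\midrule
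$\DSub$ & $\rho^*(\vec H)$ & \cite{BLR23} under ETH; see Section~\ref{sec:related}\\
$\DInd$ & $\alpha_s(\vec H)$ & \cite{BLR23}\\
$\DHom$ & $\aw(\cR(\vec H))$ & no dichotomy\\
$\DMot$ & $w(\zeta)$ & no dichotomy\\
\bottomrule
\end{tabular}
\caption{The classifications, for recursively enumerable classes.}\label{tab:main}
\end{table}

To read Theorem~\ref{thm:bounds} in terms of exponents, let $\ex(\zeta)$ be the infimum of all $c$ such that $\zeta$ can be evaluated in time $f(d(\vec G))|\vec G|^c$. Let $\gamma(t)\le t$ be the infimum of all $c$ such that $\Jn_t$ can be solved in time $O(2^{cL})$. For $\rho^*=\rho^*(\vec H)$, Theorems~\ref{thm:bounds} and~\ref{thm:widths} give
\begin{equation}\label{eq:exponent}
 \gamma(t)\le O\big(1+\ex(\subs{\vec H}{\star})\big)
 \qquad\text{for all }t\le c_1\rho^*/\log2\rho^*,
\end{equation}
where $c_1>0$ is a constant. The same holds for induced copies with $\alpha_s$. Up to the logarithm and the constants, \eqref{eq:exponent} is the best possible bound in terms of $\rho^*$. Indeed, the pattern made of $t$ disjoint arcs has $\rho^*=t$, and counting homomorphisms from any of its quotients is an instance of $\Jn_t$ of arity $2\lceil\log|V(\vec G)|\rceil$. By Fact~\ref{fact:basis} below, its exponent is therefore $O(1+\gamma(t))$.

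The algorithm comes from the following theorem of independent interest. For a class $\mathcal C$ of hypergraphs, $\CSP(\mathcal C)$ asks for the number of solutions of a constraint satisfaction instance whose hypergraph is in $\mathcal C$. The parameter is the size of the hypergraph.

\begin{theorem}\label{thm:csp}
The solutions of an instance $I$ with hypergraph $\cH$ can be counted in time $f(|\cH|)\cdot|I|^{O(a\log2a)}$, where $a=\aw(\cH)$. Moreover, $\aw(\cH)\le\subw(\cH)\le O(a\log 2a)$. For a recursively enumerable class $\mathcal C$, the problem $\CSP(\mathcal C)$ is fixed-parameter tractable if $\mathcal C$ has bounded submodular width, and $\SW$-hard otherwise.
\end{theorem}

Finally, we obtain a classification for undirected hosts of small degeneracy, a case left open in~\cite{BR21,BLR23}.

\begin{corollary}\label{cor:degenerate}
Let $C$ be a recursively enumerable class of graphs. Consider counting homomorphisms from $H\in C$ to a graph $G$, parameterised by $|H|$ plus the degeneracy of $G$. The problem is fixed-parameter tractable if $\aw(\cR(\vec H))$ is bounded over all acyclic orientations $\vec H$ of graphs in $C$, and $\SW$-hard otherwise.
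\end{corollary}

\section{Technical Overview}\label{sec:overview}
\subsection{Upper bounds}
Marx's decision algorithm~\cite{Marx13} splits an instance according to statistics of partial solutions that span several constraints. Each piece receives its own tree decomposition. The splitting introduces constraints that need not fit inside a bag, so the same solution may be found in several pieces. This is the obstacle to counting.

We split only the input relations. Every piece then has the original hypergraph, and the solution sets of the pieces are disjoint. The price is that we no longer obtain a submodular function on all vertex sets. We obtain only a \emph{degree system}, which records degrees inside each edge separately. Our main structural result (Theorem~\ref{thm:decomp}) is that this information suffices.

The proof goes through a flow parameter, the \emph{linkage number} $k=O(\aw(\cH))$. Linear programming duality gives a fractional balanced separator of weight $O(k)$. We round it by a random low-diameter partition, arranged so that whenever the separator contains a vertex it also contains all its heavier neighbours. When the separator is enumerated from heavy to light vertices, the degree bounds of the individual relations then apply.

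\subsection{Lower bounds}
In an optimal flow, $\Omega(k)$ edges each carry a constant share of their capacity on disjoint sets of paths. We place one constraint of a $\Jn_t$ instance on each of these edges. Every Boolean variable is sent through a random common vertex to all constraints that use it. To pass to digraphs, we build a host whose vertices are partial assignments to reachability sets. This works for every pattern and replaces the minor operations of~\cite{BLR23}. For Theorem~\ref{thm:widths} we identify sources in random groups of constant size, which produces an expanding quotient.

\subsection{Related Work and Outlook}\label{sec:related}
The closest recent work is by Lanzinger~\cite{Lan26}. He proved that the decision problem for constraint satisfaction is $\mathsf{W[1]}$-hard on classes of unbounded submodular width, using the clique embeddings of~\cite{FKZ23} and encoding vertices by digits. Combined with the reductions of~\cite{BLR23}, this already removes ETH from the classification of $\DSub$, and we do not claim that consequence as new. He also classified counting on classes of bounded incidence degeneracy or bounded independence number. On those classes he bounds the fractional hypertree width by $O(a\log 2a)$, using the rounding theorem of~\cite{KLSSX24}, and he states the general counting question as open. Our algorithm needs no restriction on the class.

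On the quantitative side, Marx~\cite{Marx13} proved $\subw=O(\aw^4)$. His ETH lower bound has a fourth root of the width in the exponent, as do the bounds for sub-hypergraph counting in~\cite{BBDRW25}. For comparison, ETH implies $\gamma(t)=\Omega(t)$: split the clauses of a sparse formula into $t$ groups. So our reductions lose a logarithm where those lose a fourth root.

We use several known ideas. Splitting relations by degrees appears in~\cite{ANSTV07,Marx13,JR18}, and our algorithm is of the kind proposed by Joglekar and R\'e~\cite{JR18}; the new part is its analysis. Our cost function is modelled on Marx's function $b^*$. Closing a separator under earlier neighbours, and the recursion in Theorem~\ref{thm:decomp}, are also his ideas~\cite{Marx13}. We observe that they can be made to work with information local to single edges. The flow duality is that of Leighton and Rao~\cite{LR99}, and the random partition and its analysis come from~\cite{CKR04,FRT04}. The linkage number is a hypergraph analogue of the flow parameters in~\cite{Marx10,CDNW25}.

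We do not show that counting is possible with exponent exactly $\subw(\cH)$, which remains open~\cite{BG26}. We also do not determine the growth of $\gamma$, or whether the criterion in Corollary~\ref{cor:degenerate} is equivalent to excluding an induced grid minor~\cite{BR21}.

\section{Preliminaries}\label{sec:prelims}
Logarithms are to base $2$. For a weight function $\mu$ and a set $X$ we write $\mu(X)=\sum_{v\in X}\mu(v)$. Hardness is under parameterised Turing reductions, and counting $q$-cliques with parameter $q$ is $\SW$-hard.

\subsection{Hypergraphs}
A hypergraph $\cH=(V,E)$ is finite and nonempty, its edges are nonempty, and every vertex lies in an edge. Two distinct vertices are \emph{adjacent} if some edge contains both. Paths, connected sets and components refer to this adjacency relation. A path has a first and a last vertex, which coincide if it has only one vertex. An induced path has at most two vertices in any edge. We write $N(C)$ for the set of vertices outside $C$ that have a neighbour in $C$.

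A \emph{tree decomposition} is a tree with a bag $B\subseteq V$ at each node, such that every edge lies in a bag and the bags containing any given vertex form a subtree. For a set function $h$, the $h$-width of $\cH$ is the minimum over tree decompositions of $\max_Bh(B)$. A \emph{fractional independent set} is a function $\mu:V\to\mathbb R_{\ge0}$ with $\mu(e)\le1$ for all $e\in E$. The \emph{adaptive width} $\aw(\cH)$ is the supremum of the $\mu$-width over all such $\mu$. The \emph{submodular width} $\subw(\cH)$ is the supremum of the $h$-width over all monotone submodular $h$ with $h(\emptyset)=0$ and $h(e)\le1$ for all $e\in E$. The \emph{fractional hypertree width} $\fhtw(\cH)$ is the $h$-width when $h(B)$ is the fractional edge cover number of $B$. We have $1\le\aw\le\subw\le\fhtw$~\cite{Marx13}.

A \emph{constraint satisfaction instance} on $\cH$ lists, for each edge $e$, a relation $T_e$ whose elements, called tuples, are assignments to the vertices of $e$. A \emph{solution} is an assignment to $V$ whose restriction to each $e$ lies in $T_e$. Several constraints on the same edge can be replaced by their intersection.

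\subsection{The directed homomorphism basis}
Digraphs may have loops and antiparallel arcs. A \emph{quotient} of $\vec H$ is obtained by identifying vertices, and an \emph{arc supergraph} by adding arcs. We use the following results.

\begin{fact}[{\cite[Sections 5 and 7]{BLR23}}, building on~\cite{CDM17}]\label{fact:basis}\leavevmode
\begin{enumerate}
\item $\subs{\vec H}{\star}$ is a directed motif parameter, computable from $\vec H$, whose support is the set of quotients of $\vec H$.
\item $\indsubs{\vec H}{\star}$ is a directed motif parameter, computable from $\vec H$. Its support contains all arc supergraphs of $\vec H$, and consists of quotients of arc supergraphs.
\item Given $\zeta$, $\vec G$ and an oracle for $\zeta$, one can compute $\homs{\vec F}{\vec G}$ for all $\vec F$ in the support of $\zeta$ in time $f(|\zeta|)|\vec G|^{O(1)}$. All queries have outdegree at most $f(|\zeta|)\cdot d(\vec G)$.
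\item Every quotient $\vec F$ of $\vec H$ satisfies $\fhtw(\cR(\vec F))\le\rho^*(\vec H)$.
\end{enumerate}
\end{fact}

\section{Counting Solutions of Constraint Satisfaction Problems}
Throughout this section we fix a hypergraph $\cH=(V,E)$.

\subsection{The linkage number}
Let $\varphi$ be a nonnegative weighting of the paths of $\cH$. Write $\varphi(u,v)$ for the total weight of the paths from $u$ to $v$. The \emph{load} of an edge is the total weight of the paths that meet it, and the \emph{congestion} of $\varphi$ is the maximum load.

\begin{definition}
A \emph{routing} of a probability distribution $\nu$ on $V$ is a weighting $\varphi$ with $\varphi(u,v)=\nu(u)\nu(v)$ for all $u,v$. The \emph{linkage number} $\lk(\cH)$ is the reciprocal of the least congestion of any routing of any distribution.
\end{definition}

A routing is a probability distribution on paths. The least congestion is attained, by compactness, and $1\le\lk(\cH)\le|E|$. From now on let $k=\lk(\cH)$.

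\begin{lemma}\label{lem:lkaw}
$k\le4\aw(\cH)$.
\end{lemma}
\begin{proof}
Take a routing of some $\nu$ with congestion $1/k$, and let $P$ be its random path. By shortcutting we may assume that $P$ is always induced. Then $\mu(v)=\frac k2\Pr[v\in P]$ is a fractional independent set. Every tree decomposition has a bag $B$ such that each component $K$ of $\cH-B$ has $\nu(K)\le1/2$. The path $P$ avoids $B$ with probability at most $\sum_K\nu(K)^2\le1/2$. Hence $\mu(B)\ge k/4$.
\end{proof}

The next lemma says that routing most of the demand is almost as difficult as routing all of it. It is used for both the upper and the lower bound.

\begin{lemma}\label{lem:partial}
Let $\nu$ be a distribution on $V$. Let $\varphi$ be a weighting of total weight at least $7/8$ with $\varphi(u,v)\le\nu(u)\nu(v)$ for all $u,v$. Then $\varphi$ has congestion at least $1/(8k)$.
\end{lemma}
\begin{proof}
For $u,v$ in the support of $\nu$ let $p(u,v)=\varphi(u,v)/(\nu(u)\nu(v))\in[0,1]$. Let $U$ be the set of those $u$ with $\sum_v\nu(v)p(u,v)\ge3/4$. Markov's inequality gives $\nu(U)\ge1/2$, so the distribution $\nu'$ obtained by conditioning $\nu$ on $U$ satisfies $\nu'\le2\nu$.

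Draw $u,u'$ independently from $\nu'$. Then draw $v$ with probability proportional to $\nu(v)p(u,v)p(u',v)$. Since $ab\ge a+b-1$ on $[0,1]^2$, these numbers sum to at least $1/2$. Finally draw a path $Q$ from $u$ to $v$ and a path $Q'$ from $u'$ to $v$, each with probability proportional to $\varphi$. Choosing a path from $u$ to $u'$ inside $Q\cup Q'$ defines a routing of $\nu'$.

A fixed path $Q_0$ from $u$ to $v$ with $\varphi(Q_0)>0$ is drawn as $Q$ with probability at most
\[
 2\nu(u)\cdot2\nu(v)p(u,v)\cdot\frac{\varphi(Q_0)}{\varphi(u,v)}=4\varphi(Q_0),
\]
and the same bound holds for $Q'$. So the routing has at most $8$ times the congestion of $\varphi$. Its congestion is at least $1/k$ by the definition of $k$.
\end{proof}

Given $s:E\to\mathbb R_{>0}$, let $x(v)=\sum_{e\ni v}s(e)$. Call a vertex set \emph{$s$-small} if any two of its vertices, equal or not, are joined by a path $P$ of $\cH$ with $x(P)\le1/16$. The path may leave the set.

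\begin{lemma}\label{lem:dual}
For every distribution $\nu$ on $V$ there is $s:E\to\mathbb R_{>0}$ with $1\le s(E)\le10k$ such that every $s$-small set $X$ has $\nu(X)\le29/30$.
\end{lemma}
\begin{proof}
Maximise the total weight of $\varphi$ subject to $\varphi(u,v)\le\nu(u)\nu(v)$ and to all loads being at most $1/(9k)$. By Lemma~\ref{lem:partial} the optimum is less than $7/8$. Duality gives numbers $z(u,v),s(e)\ge0$ with
\[
 \sum_{u,v}\nu(u)\nu(v)z(u,v)+\frac{s(E)}{9k}<\frac78
 \qquad\text{and}\qquad
 z(u,v)+\sum_{e:\,e\cap P\ne\emptyset}s(e)\ge1
\]
for every path $P$ from $u$ to $v$. In particular $s(E)<9k$. Add $1/|E|$ to every $s(e)$. This preserves the path inequalities, makes $s$ positive, and gives $1\le s(E)\le10k$. The sum in the path inequality is at most $x(P)$. So if $X$ is $s$-small, then $z\ge15/16$ on $X\times X$, and $\nu(X)^2<14/15<(29/30)^2$.
\end{proof}

\subsection{Degree systems and tree decompositions}
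\begin{definition}
A \emph{degree system} consists of numbers $\delta_e(v\mid A)\ge0$, for $e\in E$, $v\in e$ and $A\subseteq e\setminus\{v\}$, such that
\begin{enumerate}
\item[(D1)] $\delta_e(v\mid A)\ge\delta_e(v\mid B)$ whenever $A\subseteq B$, and
\item[(D2)] $\sum_i\delta_e(v_i\mid\{v_1,\dots,v_{i-1}\})\le1$ for every ordering $v_1,v_2,\dots$ of $e$.
\end{enumerate}
For $A\subseteq V\setminus\{v\}$ let $\delta(v\mid A)=\min_{e\ni v}\delta_e(v\mid A\cap e)$. The \emph{cost} of $Z\subseteq V$ is
\[
 g(Z)=\min_{<}\ \sum_{v\in Z}\delta(v\mid Z_{<v}),
\]
where $<$ ranges over the linear orders of $Z$ and $Z_{<v}=\{u\in Z:u<v\}$.
\end{definition}

No consistency between different edges is required. By (D1),
\begin{equation}\label{eq:local}
 \delta(v\mid B)\le\delta(v\mid A)\quad\text{whenever $B$ contains every neighbour of $v$ that lies in $A$.}
\end{equation}
Listing $Y$ and then $Z\setminus Y$ therefore shows that $g(Y\cup Z)\le g(Y)+g(Z)$. Also $g(\{v\})\le1$ by (D2). The function $g$ need not be monotone.

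\begin{lemma}\label{lem:round}
Fix a degree system, and let $s:E\to\mathbb R_{>0}$ have total weight $\sigma\ge1$. There is a set $Z$ of cost $O(\sigma\log2\sigma)$ such that every component of $\cH-Z$ is $s$-small.
\end{lemma}
\begin{proof}
Let $r=2^{-7}$ and $\eta=r/8$. Define the \emph{level} $y(v)$ by rounding $x(v)$ up to a number of the form $2^j$ with $j\in\mathbb Z$, and then taking the minimum with $\eta$. Thus $y(v)<2x(v)$. Call $v$ \emph{heavy} if $y(v)=\eta$ and \emph{light} otherwise. Light vertices satisfy $x(v)\le y(v)<\eta$. Let $V_p$ be the set of vertices of level $p$.

\medskip\noindent\emph{Step 1: the cost of closed sets.}
Call $Z$ \emph{closed} if, for each $v\in Z$, it contains all neighbours of $v$ of strictly higher level. For an edge $e$ and a level $p$, let $m(e,p)$ be the maximum, over all linear orders of $e\cap V_p$, of
\[
 \sum_{v\in e\cap V_p}\delta_e\big(v\ \big|\ \{u\in e:y(u)>p\}\cup\{u\in e\cap V_p:u<v\}\big).
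\]
Concatenate maximising orders from the highest level to the lowest. Then (D2) gives
\begin{equation}\label{eq:levels}
 \sum_pm(e,p)\le1 .
\end{equation}
We claim that every closed set $Z$ satisfies
\begin{equation}\label{eq:closed}
 g(Z)\le2\sum_{e\in E}s(e)\sum_{p:\ Z\cap e\cap V_p\ne\emptyset}\frac{m(e,p)}p .
\end{equation}
Order $Z$ by nonincreasing level. A minimum is at most a weighted average, so for $v\in Z\cap V_p$,
\[
 \delta(v\mid Z_{<v})\le\sum_{e\ni v}\frac{s(e)}{x(v)}\,\delta_e(v\mid Z_{<v}\cap e)
 \le\frac2p\sum_{e\ni v}s(e)\,\delta_e(v\mid Z_{<v}\cap e).
\]
Since $Z$ is closed, $Z_{<v}\cap e$ consists of \emph{all} vertices of $e$ of level above $p$, together with the earlier vertices of $Z\cap e\cap V_p$. Hence the sum of $\delta_e(v\mid Z_{<v}\cap e)$ over $v\in Z\cap e\cap V_p$ is an initial part of one of the sums that define $m(e,p)$. This proves~\eqref{eq:closed}.

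\medskip\noindent\emph{Step 2: a small net.}
Let $G$ be the graph on the light vertices in which adjacent $u,v$ are joined by a link of length $\max\{y(u),y(v)\}$. Distances and balls refer to $G$. Shortest paths are induced: a subpath from $u$ to $v$ with an inner vertex has length at least $y(u)+y(v)$, which is more than the length of a link $uv$.

Choose a maximal set of light vertices with pairwise distances greater than $r$, and call them \emph{centres}. Every light vertex is within distance $r$ of a centre. We claim that each component of $G$ has at most $64\sigma/r$ centres.

Suppose a component has at least two. For each of its centres $c$ take a shortest path to another centre, and let $P_c$ be its longest initial segment of length at most $r/4$. The length of $P_c$ is at least $r/4-\eta=r/8$. As $P_c$ is induced, its length is also at most
\[
 2y(P_c)\le4x(P_c)\le8\sum_{e:\,e\cap P_c\ne\emptyset}s(e).
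\]
So the edges that meet $P_c$ have total weight at least $r/64$. No edge meets both $P_c$ and $P_{c'}$ for $c\ne c'$, since otherwise $\dist(c,c')\le r/2+\eta<r$. The claim follows.

\medskip\noindent\emph{Step 3: a random partition.}
Choose $\theta\in[r,2r]$ uniformly, and independently order the centres uniformly at random. Put each light vertex in the \emph{cluster} of the first centre at distance at most $\theta$ from it. For every nonempty set $B$ of light vertices of diameter at most $\Delta<\infty$,
\begin{equation}\label{eq:pad}
 \Pr[B\text{ meets two clusters}]=O(\Delta\log2\sigma).
\end{equation}
To see this, list the centres $c_1,\dots,c_n$ in the component of $B$ by nondecreasing distance from $B$. Suppose that $B$ meets two clusters, and let $c_j$ be the first centre in the random order with $\dist(c_j,B)\le\theta$. Then $\theta<\dist(c_j,B)+\Delta$, since otherwise all of $B$ would join $c_j$. Also $c_j$ precedes $c_1,\dots,c_{j-1}$. For fixed $j$, the condition on $\theta$ and the condition on the order are independent, with probabilities at most $\Delta/r$ and $1/j$. Summing over $j\le n\le64\sigma/r$ proves~\eqref{eq:pad}.

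\medskip\noindent\emph{Step 4: the separator.}
Let $Z$ consist of all heavy vertices and all light vertices $v$ for which the ball $B(v,2y(v))$ meets two clusters.

The set $Z$ is closed. Indeed, let $v\in Z$ be light and let $u$ be a light neighbour of higher level. Then $y(u)\ge2y(v)$ and $\dist(u,v)\le y(u)$. Hence $B(v,2y(v))\subseteq B(u,2y(u))$, and $u\in Z$.

If two adjacent light vertices are in different clusters, then one whose level is at least that of the other is in $Z$. So each component of $\cH-Z$ lies in one cluster. Any two of its vertices are thus joined by a path $P$ in $G$ of length at most $4r$. Charging each vertex but the first to the preceding link gives $x(P)\le4r+\eta\le1/16$. So the components are $s$-small.

It remains to bound the cost. Let $p<\eta$ and $v_0\in e\cap V_p$. All balls $B(v,2p)$ with $v\in e\cap V_p$ lie in $B(v_0,3p)$. By~\eqref{eq:pad}, $Z$ meets $e\cap V_p$ with probability $O(p\log2\sigma)$. This bound also holds for $p=\eta$, as $\eta$ is a constant. Taking expectations in~\eqref{eq:closed} and using~\eqref{eq:levels} gives $\mathbb E[g(Z)]=O(\sigma\log2\sigma)$.
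\end{proof}

\begin{theorem}\label{thm:decomp}
For every degree system, $\cH$ has a tree decomposition in which each bag is contained in a set of cost $O(k\log2k)$.
\end{theorem}
\begin{proof}
Lemmas~\ref{lem:dual} and~\ref{lem:round} give a number $b=O(k\log2k)$ with the following property. For every $\mu:V\to\mathbb R_{\ge0}$ there is a set $Z$ with $g(Z)\le b$ such that each component $K$ of $\cH-Z$ has $\mu(K)\le\frac{29}{30}\mu(V)$. (If $\mu=0$, take $Z=\emptyset$.)

We prove the following by induction on $|C|$. Let $C$ be a nonempty connected set, and let $W\supseteq N(C)$ have cost at most $30b+29$. Then there is a rooted tree of bags inside $C\cup N(C)$ such that:
\begin{itemize}
\item the root bag contains $N(C)$, and every edge that meets $C$ lies in a bag;
\item the bags containing any given vertex form a subtree;
\item every bag is contained in a set of cost at most $31b+30$.
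\end{itemize}
The theorem follows by taking $W=\emptyset$ for each component $C$ of $\cH$ and joining the trees.

Pick $v\in C$ and let $W'=W\cup\{v\}$, so that $g(W')\le30b+30$. Fix an optimal order of $W'$. Let $\mu(u)=\delta(u\mid W'_{<u})$ for $u\in W'$, and $\mu(u)=0$ otherwise. Take $Z$ for this $\mu$ as above. The root bag is
\[
 B=(W'\cup Z)\cap(C\cup N(C)).
\]
It contains $N(C)$ and $v$, and $g(W'\cup Z)\le31b+30$.

Let $C'$ be a component of $C\setminus B$. Then $|C'|<|C|$ and $N(C')\subseteq B$. Let $K$ be the component of $\cH-Z$ that contains $C'$, and put $W''=Z\cup(W'\cap K)$. A vertex of $N(C')$ outside $Z$ lies in both $W'$ and $K$, so $N(C')\subseteq W''$.

Order $W''$ by listing $Z$ optimally and then $W'\cap K$ in the order of $W'$. Every neighbour of a vertex $u\in W'\cap K$ is in $K\cup Z$. So the neighbours that precede $u$ in $W'$ also precede it in $W''$. By~\eqref{eq:local},
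\[
 g(W'')\le g(Z)+\mu(K)\le b+\tfrac{29}{30}(30b+30)=30b+29 .
\]
Apply the induction hypothesis to each pair $(C',W'')$, and attach the resulting roots to $B$. An edge that meets $C$ either meets some $C'$ or lies in $B$. A vertex of $C'$ occurs only in the tree for $C'$. Any other vertex of that tree lies in $N(C')$, and hence in both its root bag and $B$. So all three conditions hold.
\end{proof}

\begin{corollary}\label{cor:widths}
$k/4\le\aw(\cH)\le\subw(\cH)\le O(k\log2k)$. In particular $k=\Omega(a/\log2a)$ for $a=\aw(\cH)$.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:lkaw} we need only bound $\subw(\cH)$. Let $h$ be as in its definition. Then $\delta_e(v\mid A)=h(A\cup\{v\})-h(A)$ is a degree system. Submodularity gives $h(Z_{<v}\cup\{v\})-h(Z_{<v})\le\delta(v\mid Z_{<v})$, so $h(Z)\le g(Z)$. Now use Theorem~\ref{thm:decomp} and the monotonicity of $h$.
\end{proof}

\subsection{Upper Bounds}
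For a nonempty relation $T$ on an edge $e$, let $\deg_T(v\mid A)$ be the largest number of values taken at $v$ by tuples of $T$ that agree on $A$. This number does not increase when $A$ grows.

\begin{lemma}\label{lem:uniform}
A nonempty relation $T$ on $e$ with at most $n$ tuples can be partitioned, in time $f(|e|)$ times a polynomial in its size, into at most $(1+\log n)^{2^{|e|}}$ nonempty parts $T'$ such that
\[
 \prod_i\deg_{T'}(v_i\mid\{v_1,\dots,v_{i-1}\})\le2^{|e|}n
\]
for every ordering $v_1,v_2,\dots$ of $e$.
\end{lemma}
\begin{proof}
For $\tau\in T$ and $A\subseteq e$, let $n_A(\tau)$ be the number of tuples of $T$ that agree with $\tau$ on $A$. Partition $T$ according to the vector $(\lfloor\log n_A(\tau)\rfloor)_{A\subseteq e}$. Let $T'$ be the part with vector $(\ell_A)$, and fix $\tau\in T'$. Fewer than $2^{\ell_A+1}$ tuples of $T$ agree with $\tau$ on $A$. Each value taken at $v$ by such a tuple of $T'$ is taken by at least $2^{\ell_{A\cup\{v\}}}$ of them. Hence $\deg_{T'}(v\mid A)\le2^{1+\ell_A-\ell_{A\cup\{v\}}}$. The product telescopes to at most $2^{|e|+\ell_\emptyset-\ell_e}\le2^{|e|}n$.
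\end{proof}

\begin{lemma}\label{lem:algo}
The solutions of an instance $I$ on $\cH$ can be counted in time $f(|\cH|)\cdot|I|^{O(k\log2k)}$.
\end{lemma}
\begin{proof}
We may assume that all relations are nonempty. Let $n$ be the size of the largest, and let $M=2^{|V|}n$. Partition every $T_e$ by Lemma~\ref{lem:uniform}. Each choice of one part $T'_e$ for every edge gives an instance on $\cH$, and every solution of $I$ solves exactly one of these instances. Their number is at most $(1+\log n)^{|E|2^{|V|}}\le f(|\cH|)\cdot n$. So it suffices to treat one of them.

The numbers $\delta_e(v\mid A)=\log_M\deg_{T'_e}(v\mid A)$ form a degree system. For $Z\subseteq V$, let $\Sol(Z)$ be the set of assignments to $Z$ that, for every edge $e$, agree on $e\cap Z$ with some tuple of $T'_e$. Take an optimal order of $Z$ and let $v\in Z$. Each element of $\Sol(Z_{<v}\cup\{v\})$ extends an element of $\Sol(Z_{<v})$, and each element of the latter has at most
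\[
 \min_{e\ni v}\deg_{T'_e}(v\mid Z_{<v}\cap e)=M^{\delta(v\mid Z_{<v})}
\]
extensions. Adding one vertex at a time, we can therefore list $\Sol(Z)$ in time $f(|\cH|)\,M^{g(Z)}|I|^{O(1)}$.

By exhaustive search, find a tree decomposition and a set $Z_B\supseteq B$ for each bag that minimise $\max_Bg(Z_B)$. It suffices to try decompositions with at most $|V|$ nodes. Costs can be compared exactly because $M^{g(Z)}$ is an integer. By Theorem~\ref{thm:decomp} the minimum is $O(k\log2k)$.

Give each bag $B$ the table of restrictions to $B$ of the elements of $\Sol(Z_B)$. A solution restricts to a row of every table. Conversely, an assignment that restricts to a row of every table is a solution, because every edge lies in a bag. We count these assignments by dynamic programming from the leaves. The count of a row is the product, over the child bags, of the sum of the counts of the compatible rows, and the answer is the sum of the counts at the root. This takes time polynomial in the total size of the tables.
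\end{proof}

\subsection{Lower Bounds}
\begin{definition}
A \emph{$t$-hub} in $\cH$ consists of edges $e_1,\dots,e_t$ and a random tuple $(Q_1,\dots,Q_t)$ of connected vertex sets such that the $Q_i$ always have a common vertex, $Q_i$ always meets $e_i$, and
\[
 \sum_{i=1}^t\Pr[Q_i\cap e\ne\emptyset]\le16\qquad\text{for every }e\in E.
\]
\end{definition}

For fixed $e_1,\dots,e_t$ these conditions form a finite rational linear program. So we can decide whether a $t$-hub exists, and if so compute one with rational probabilities.

\begin{lemma}\label{lem:hub}
If $1\le t\le k/8$, then $\cH$ has a $t$-hub.
\end{lemma}
\begin{proof}
Let $\varphi$ be a routing of $\nu$ with congestion $1/k$. In round $i=1,\dots,t$, choose an edge $e_i$ such that the set $\mathcal P_i$ of remaining paths that meet $e_i$ has weight at least $1/(8k)$, and remove $\mathcal P_i$. Each round removes weight at most $1/k$. So weight at least $7/8$ remains before every round, and $e_i$ exists by Lemma~\ref{lem:partial}.

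Draw a vertex $z$ from $\nu$. For each $i$, independently of $z$, draw $P_i\in\mathcal P_i$ with probability proportional to $\varphi$, and let $u_i$ be its first vertex. Then draw a path $P'_i$ from $u_i$ to $z$ with probability proportional to $\varphi$. The set $Q_i=P_i\cup P'_i$ is connected, contains $z$ and meets $e_i$.

The sets $\mathcal P_i$ are disjoint, so $\sum_i\Pr[P_i=P]\le8k\,\varphi(P)$ for every path $P$. It follows that $\sum_i\Pr[u_i=u]\le8k\,\nu(u)$ for every vertex $u$. Since $z$ is independent of $u_i$, this in turn gives $\sum_i\Pr[P'_i=P]\le8k\,\varphi(P)$. Summing both bounds over the paths that meet $e$ gives at most $8+8$.
\end{proof}

\begin{lemma}\label{lem:reduction}
Suppose $\cH$ has a $t$-hub. An instance of $\Jn_t$ of arity $L$ can be transformed in time $f(|\cH|)\cdot2^{O(L)}$ into an instance on $\cH$ with the same number of solutions.
\end{lemma}
\begin{proof}
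Since every $Q_i$ meets some edge, $t\le16|E|$. Compute a $t$-hub, with outcomes $\omega\in\Omega$ of probability $p_\omega>0$. By repeating constraints we may assume that there are exactly $t$, with variable sets $S_1,\dots,S_t$.

For nonempty $J\subseteq[t]$, let $X_J$ be the set of variables that occur in exactly the constraints indexed by $J$. Distribute $X_J$ among the outcomes so that $\omega$ receives at most $\lceil p_\omega|X_J|\rceil$ variables. If $\xi\in X_J$ goes to $\omega$, let $U(\xi)=\bigcup_{i\in J}Q_i(\omega)$. This set is connected. For $v\in V$ let $X(v)=\{\xi:v\in U(\xi)\}$, and for $e\in E$ let $X(e)=\bigcup_{v\in e}X(v)$. Then $S_i\subseteq X(e_i)$, and
\begin{align*}
 |X(e)|&\le\sum_J\sum_\omega(p_\omega|X_J|+1)\cdot\big|\{i\in J:Q_i(\omega)\cap e\ne\emptyset\}\big|\\
 &\le\sum_{i=1}^t|S_i|\Pr[Q_i\cap e\ne\emptyset]+t2^t|\Omega|\ \le\ 16L+f(|\cH|).
\end{align*}

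The values of a vertex $v$ are the Boolean assignments to $X(v)$. For each assignment $a$ to $X(e)$ that satisfies all constraints $i$ with $e_i=e$, put the tuple $(a|_{X(v)})_{v\in e}$ in $T_e$. This can be done in the stated time.

Every satisfying assignment gives a solution, and different assignments give different solutions. Conversely, consider a solution. Adjacent vertices of $U(\xi)$ agree on $\xi$, and $U(\xi)$ is connected. So the solution comes from a single assignment to all variables, and $T_{e_i}$ ensures that this assignment satisfies constraint $i$.
\end{proof}

\subsection{Proof of the Classification}
\begin{proof}[Proof of Theorem~\ref{thm:csp}]
The running time and the width bounds follow from Lemma~\ref{lem:algo} and Corollary~\ref{cor:widths}. They give tractability when the submodular width is bounded.

Otherwise the linkage number is unbounded on $\mathcal C$. To count the $q$-cliques of an $n$-vertex graph, with $q\ge2$, represent each of $q$ vertices by $\lceil\log n\rceil$ bits. For each pair, add the constraint that the two strings encode adjacent vertices. This is an instance of $\Jn_t$ with $t=\binom q2$ and $L=2\lceil\log n\rceil$, and it has $q!$ solutions for each clique. Enumerate $\mathcal C$ until a hypergraph with a $t$-hub appears, which happens by Lemma~\ref{lem:hub}. Then apply Lemma~\ref{lem:reduction}. The whole reduction takes time $f(q)\,n^{O(1)}$.
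\end{proof}

\section{Counting Homomorphisms}
\subsection{Upper Bounds}
The following translation is from~\cite{BLR23}; we include the short argument.

\begin{lemma}\label{lem:tocsp}
In time $f(|\vec F|,d(\vec G))\,|\vec G|^{O(1)}$ one can construct an instance on $\cR(\vec F)$ whose solutions are the homomorphisms from $\vec F$ to $\vec G$.
\end{lemma}
\begin{proof}
Let $T_e$ be the set of homomorphisms from $\vec F[e]$ to $\vec G$. Every arc of $\vec F$ lies inside some edge $e$, so the solutions are as claimed. The digraph $\vec F[e]$ has a spanning tree directed away from a root. To list $T_e$, try all images of the root, and then at most $d(\vec G)$ images for each further vertex along the tree.
\end{proof}

\subsection{Lower Bounds}
Let $\chi$ be a homomorphism from $\vec G$ to $\vec F$. A homomorphism $\psi$ from $\vec F$ to $\vec G$ is \emph{colour-prescribed} if $\chi\circ\psi$ is the identity.

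\begin{lemma}\label{lem:fromcsp}
Given $\vec F$ and an instance $I$ on $\cR(\vec F)$, one can construct in polynomial time a digraph $\vec G$ with $d(\vec G)\le d(\vec F)$ and a homomorphism $\chi$ from $\vec G$ to $\vec F$, such that the colour-prescribed homomorphisms are in bijection with the solutions of $I$.
\end{lemma}
\begin{proof}
An edge that contains $v$ also contains $R(v)$. Let $A_v$ be the set of restrictions to $R(v)$ of the tuples in $T_e$, over all edges $e\ni v$. If $v$ lies in a source component, then $R(v)$ is the only edge containing $v$, so $A_v=T_{R(v)}$.

The vertices of $\vec G$ are the pairs $(v,a)$ with $a\in A_v$, and $\chi(v,a)=v$. For each arc $(u,v)$ of $\vec F$ and each $a\in A_u$, add an arc from $(u,a)$ to $(v,a|_{R(v)})$. The head exists because $R(v)\subseteq R(u)$. The outdegree of $(u,a)$ equals that of $u$.

A colour-prescribed homomorphism is a choice of $a_v\in A_v$ for every $v$, with $a_v=a_u|_{R(v)}$ for every arc $(u,v)$. Given such a choice, define $a(v)=a_v(v)$. Following directed paths shows that $a_u=a|_{R(u)}$ for all $u$. Taking $u$ in each source component shows that $a$ solves $I$. Conversely, a solution $a$ gives the valid choice $a_u=a|_{R(u)}$. These two maps are inverse to each other.
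\end{proof}

The colours are removed in the standard way. The number of colour-prescribed homomorphisms is
\begin{equation}\label{eq:ie}
 \frac1{|\mathrm{Aut}(\vec F)|}\sum_{J\subseteq V(\vec F)}(-1)^{|V(\vec F)\setminus J|}\cdot\homs{\vec F}{\vec G[\chi^{-1}(J)]} .
\end{equation}
Indeed, the sum counts the homomorphisms $\psi$ for which $\chi\circ\psi$ is surjective, and hence is an automorphism. Each automorphism arises equally often.

\subsection{Proof of the Classification}
\begin{proof}[Proof of Theorem~\ref{thm:bounds}]
For the first part, apply Lemma~\ref{lem:tocsp} and Theorem~\ref{thm:csp} to each digraph in the support of $\zeta$.

For the second part, Corollary~\ref{cor:widths} shows that some $\vec F$ in the support has $\lk(\cR(\vec F))\ge8t$, provided $c_0$ is small enough. By Lemma~\ref{lem:hub} we can therefore find an $\vec F$ in the support for which $\cR(\vec F)$ has a $t$-hub. Lemmas~\ref{lem:reduction} and~\ref{lem:fromcsp} and formula~\eqref{eq:ie} reduce $\Jn_t$ to counting homomorphisms from $\vec F$ into hosts of size $f(|\zeta|)2^{O(L)}$ and outdegree at most $d(\vec F)$. Fact~\ref{fact:basis}(3) computes these counts with the oracle for $\zeta$.
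\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the width is bounded, use the first part of Theorem~\ref{thm:bounds}. Otherwise, express counting $q$-cliques as an instance of $\Jn_t$ as before. Enumerate $\cZ$ until some $\zeta$ has a digraph $\vec F$ in its support for which $\cR(\vec F)$ has a $t$-hub. This search ends by Corollary~\ref{cor:widths} and Lemma~\ref{lem:hub}. Now run the reduction above. It takes time $f(q)\,n^{O(1)}$, and every query has parameter at most $f(q)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:degenerate}]
In polynomial time, orient $G$ acyclically so that the outdegree of the result $\vec G$ is at most the degeneracy of $G$. Each homomorphism from $H$ to $G$ induces a unique acyclic orientation of $H$. Hence $\homs HG=\sum_{\vec H}\homs{\vec H}{\vec G}$, where $\vec H$ ranges over the acyclic orientations. This gives the algorithm.

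For hardness, find an acyclic orientation $\vec H$ of some $H\in C$ for which $\cR(\vec H)$ has the required hub, and apply Lemmas~\ref{lem:reduction} and~\ref{lem:fromcsp}. The host $\vec G$ maps homomorphically to $\vec H$, so it is acyclic. Its underlying graph $G$ therefore has degeneracy at most $d(\vec H)$. The colours determine the direction of every arc, so the colour-prescribed homomorphisms from $H$ to $G$ are exactly those from $\vec H$ to $\vec G$. Formula~\eqref{eq:ie} holds for undirected graphs as well, and it queries only subgraphs of $G$.
\end{proof}

\section{Counting Subgraphs}
Fact~\ref{fact:basis}(1) and (4) give $w(\subs{\vec H}{\star})\le\rho^*(\vec H)$. The first half of Theorem~\ref{thm:widths} is completed by the next lemma.

\begin{lemma}
Every digraph $\vec H$ has a quotient $\vec F$ with $\aw(\cR(\vec F))=\Omega(\rho^*(\vec H))$.
\end{lemma}
\begin{proof}
Let $r=\rho^*(\vec H)$ and $\Lambda=2^{15}$. Since $\aw\ge1$, we may assume that $r\ge4\Lambda$.

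Consider the strongly connected components that are not source components and are entered only from source components. Let $X$ contain one vertex from each of them. Every vertex outside the source components is reachable from $X$, and no vertex of $X$ is reachable from another. For a source component $S$ let $e_S=R(S)\cap X$. A weighting of the source components that covers $X$ covers everything reachable from $X$. By duality, $r$ is therefore the maximum of $\mu(X)$ over all $\mu:X\to\mathbb R_{\ge0}$ with $\mu(e_S)\le1$ for all $S$. Fix an optimal $\mu$.

We use two kinds of identification. First, we may identify vertices of $X$. This leaves the source components unchanged and replaces each $e_S$ by its image, because no vertex of $X$ reaches another. Second, we may take a group of source components and identify one vertex from each. The group then becomes one source component, which reaches the union of the corresponding sets $e_S$.

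\medskip\noindent\emph{Step 1: disjoint heavy sets.}
As long as possible, choose $S_i$ such that $K_i=e_{S_i}\setminus(K_1\cup\dots\cup K_{i-1})$ has $\mu(K_i)\ge1/2$. Suppose this stops after $t$ rounds. The components $S_1,\dots,S_t$ are distinct. The restriction of $2\mu$ to the remaining vertices is feasible, so those vertices have $\mu$-weight at most $r/2$. As $\mu(K_i)\le1$, we get $t\ge r/2\ge2\Lambda$.

\medskip\noindent\emph{Step 2: links.}
A \emph{link} is a tuple $(u,v;i,j)$ with $i\ne j$, $u\in e_{S_i}$ and $v\in e_{S_j}$, such that $u$ and $v$ lie in a common set $e_S$. We allow $u=v$. After possibly identifying vertices of $X$, we find a function $\mu'\ge0$ with $\mu'(e_S)\le1$ for all $S$, and nonnegative weights on links, such that:
\begin{itemize}
\item the total weight of the links is at least $t/8$;
\item the links involving a vertex $u$ have weight at most $\mu'(u)$;
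\item the links involving an index $i$ have weight at most $1$.
\end{itemize}
First try $\mu'=\mu$, using only links with $u\in K_i$ and $v\in K_j$. Maximise the total weight subject to the second condition. The third condition then holds because $\mu(K_i)\le1$. If the total is at least $t/8$, we are done.

Otherwise, call $u$ saturated if its links have weight exactly $\mu(u)$. The saturated vertices have $\mu$-weight less than $t/4$. So there are $q>t/2$ sets $K_i$ that contain an unsaturated vertex $v_i$; renumber them $K_1,\dots,K_q$. By maximality, no set $e_S$ contains two of the $v_i$. For $j\le q/2$, identify $v_{2j-1}$ and $v_{2j}$ into a vertex $u_j$. Let $\mu'$ be the indicator function of the $u_j$, and give weight $1$ to each link $(u_j,u_j;2j-1,2j)$ and weight $0$ to all others. As $\lfloor q/2\rfloor\ge t/8$, all conditions hold.

\medskip\noindent\emph{Step 3: grouping the sources.}
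For $I\subseteq[t]$, let $\cut(I)$ be the weight of the links with exactly one index in $I$. Call $I$ \emph{balanced} if $t/3\le|I|\le2t/3$. We claim that $[t]$ can be partitioned into groups of size at most $\Lambda$ so that every balanced union $I$ of groups has $\cut(I)\ge t/36$.

Fix a partition into $\lceil t/\Lambda\rceil$ blocks of size at most $\Lambda$, and let the groups be their images under a uniformly random permutation $\pi$. Let $A$ be a balanced union of blocks. Each link is cut by $\pi(A)$ with probability at least $4/9$, so $\mathbb E[\cut(\pi(A))]\ge t/18$. A transposition changes the cut by at most $2$. So exposing $\pi$ one value at a time gives a martingale with differences at most $2$, and Azuma's inequality yields
\[
 \Pr\big[\cut(\pi(A))<t/36\big]\le\exp\Big(-\frac{(t/36)^2}{8t}\Big)=\exp(-t/10368).
\]
There are at most $2^{2t/\Lambda}<\exp(t/10368)$ choices of $A$, which proves the claim.

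Merge the components $S_i$ within each group, and let $\vec F$ be the resulting quotient of $\vec H$. Each edge of $\cR(\vec F)$ meets the image of $X$ in a union of at most $\Lambda$ sets $e_S$. Hence $\mu'/\Lambda$, extended by zero, is a fractional independent set of $\cR(\vec F)$.

\medskip\noindent\emph{Step 4: a heavy bag.}
Take any tree decomposition $\mathcal T$ of $\cR(\vec F)$. Place each group at a node whose bag contains the edge of that group. There is a node $z$, with bag $B$, such that each component of $\mathcal T-z$ receives at most $t/2$ indices. Partition $[t]$ into \emph{pieces}: one for each component of $\mathcal T-z$, and one for each group placed at $z$. Every piece has size at most $t/2$, so some union $I$ of pieces is balanced.

Let $(u,v;i,j)$ be a link cut by $I$, and suppose that $u,v\notin B$. Then neither the group of $i$ nor that of $j$ is placed at $z$. So the bags containing $u$ and the bags containing $v$ lie in different components of $\mathcal T-z$. This is impossible, since $u$ and $v$ lie in a common edge. Thus every link cut by $I$ involves a vertex of $B$, and $\mu'(B)\ge\cut(I)\ge t/36$. We conclude that $\aw(\cR(\vec F))\ge t/(36\Lambda)\ge r/(72\Lambda)$.
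\end{proof}

\section{Counting Induced Subgraphs}
We prove the second half of Theorem~\ref{thm:widths}. The argument is that of~\cite[Section 8]{BLR23}, with expanders in place of cliques.

\begin{lemma}
$w(\indsubs{\vec H}{\star})=\Theta(\alpha_s(\vec H))$.
\end{lemma}
\begin{proof}
Neither adding arcs nor identifying vertices increases the number of source components. By Fact~\ref{fact:basis}(2), for every $\vec F$ in the support the hypergraph $\cR(\vec F)$ has at most $\alpha_s(\vec H)$ edges. The decomposition with a single bag gives $\aw(\cR(\vec F))\le\alpha_s(\vec H)$.

For the lower bound we may assume that $\alpha_s(\vec H)$ is large. Let $q$ be the largest even number with $5q/2\le\alpha_s(\vec H)$. Take a cubic expander $K$ on $q$ vertices; it has treewidth $\Omega(q)$~\cite{GM09}. Represent its $q$ vertices and $3q/2$ edges by vertices of $\vec H$ from distinct source components. Add arcs from the representative of each edge to the representatives of its two ends. The result $\vec F$ is an arc supergraph of $\vec H$, so it lies in the support.

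Only the new arcs enter the original source components. So the source component of an edge representative reaches exactly two vertex representatives, and every other source component of $\vec F$ reaches none. Giving weight $1/2$ to each vertex representative therefore defines a fractional independent set of $\cR(\vec F)$. A tree decomposition of $\cR(\vec F)$ restricts to one of $K$, so some bag has weight $\Omega(q)$.
\end{proof}

\end{document}
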